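\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\Sol{\mathcal{S}}
\newcommand\Ext{\mathcal{E}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\li}{li}

\begin{document}

\title[Slow mixing on non-integrable hyperbolic attractors]
{Slow mixing on non-integrable hyperbolic attractors of any finite smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
  For every finite $r\geq2$ and every dimension $d>r+1$, a $C^r$ flow is
  constructed with a hyperbolic attractor whose strong stable and unstable
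  foliations are not jointly integrable, and on which no equilibrium state
  mixes exponentially.  The form of the Bowen--Ruelle conjecture for
  non-integrable attractors thus fails in each finite smoothness class.  For
  these flows the prime orbit theorem has no power saving.  In higher
  dimension the correlations of a $C^\infty$ observable under the SRB measure
  can be made to decay no faster than an arbitrarily small power of time, and
  the central limit theorem fails for the time-one map.  The construction
  rests on the fact that, on a thick solenoid, a H\"older function of the
  angle is cohomologous to a highly differentiable function.
\end{abstract}

\maketitle
\tableofcontents

\noindent{\em Keywords}: Hyperbolic attractor, decay of correlations,
Bowen--Ruelle conjecture, solenoid, central limit theorem, prime orbit theorem

\section{Introduction}\label{Sect1}\noindent
Let $V$ be a vector field of class $C^r$, $2\leq r<\infty$, on a smooth
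$d$-dimensional manifold $M$, and let $\varphi_t$ be its flow.  Non-integer
values of $r$ refer to H\"older classes.  Suppose that $\Lambda\subset M$ is a
hyperbolic attractor.  That is, $\Lambda$ is a compact transitive invariant
set, not reduced to a single orbit, which attracts a neighbourhood of itself
and carries an invariant splitting
\begin{equation*}
  T_\Lambda M=E^s\oplus\R V\oplus E^u
\end{equation*}
with $E^s$ uniformly contracted and $E^u$ uniformly expanded.  We write
$W^{ss}$ and $W^{uu}$ for the strong stable and strong unstable leaves.

By an equilibrium state we always mean that of a H\"older potential on
$\Lambda$.  The SRB measure and the measure of maximal entropy are examples
\cite{BR}.  Given an equilibrium state $\bar\mu$ and a real function $f$ of
mean zero, let
\begin{equation}\label{eq:Corr}
  \rho_f(t)=\int f\,(f\circ\varphi_t)\,d\bar\mu,\qquad
  S_nf=\sum_{j=0}^{n-1}f\circ\varphi_j
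\end{equation}
be the correlation function and the ergodic sums of the time-one map.  If
$\bar\mu$ is exponentially mixing, then $\rho_f$ decays exponentially for every
H\"older $f$, and in particular the laws of $n^{-1/2}S_nf$ are tight.

The two strong foliations are called jointly integrable if there is
$\varepsilon>0$ such that, for all $z\in\Lambda$ and
$z'\in W^{ss}_\varepsilon(z)\cap\Lambda$, the local strong stable leaf of each
point of $W^{uu}_\varepsilon(z)$ meets the local strong unstable leaf of $z'$.
Our standing condition is the opposite one:
$$
\hbox{$W^{ss}$ and $W^{uu}$ are not jointly integrable on $\Lambda$.}
\leqno\hbox{(NI)}
$$

Bowen and Ruelle \cite{BR} asked whether mixing Axiom~A flows mix
exponentially.  The counterexamples of Ruelle \cite{Ru} and Pollicott
\cite{Po} are suspensions with locally constant roof, for which the foliations
are jointly integrable.  Attention has therefore turned to the following
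question.

\begin{problem}\label{MainProblem}
  Does (NI) imply that the SRB measure, or every equilibrium state, of a
  hyperbolic attractor is exponentially mixing?
\end{problem}

The answer is positive for the SRB measure of Anosov flows with $C^1$ strong
foliations \cite{Do1}, for the volume of contact Anosov flows \cite{Li}, and
for all equilibrium states of $C^\infty$ Anosov flows in dimension three
\cite{TZ}.  When the strong stable foliation is of class $C^{1+\alpha}$, there
are positive answers for attractors with $\dim E^u=1$ \cite{ABV,AM,DV} and for
Anosov flows \cite{BW}.  A positive answer without any assumption on the
foliations is proposed by Daltro and Varandas \cite{DV}, see also the
introduction of \cite{BW}.  It is asserted in the preprint \cite{Ar} for the
SRB measure of codimension one attractors of $C^2$ vector fields.  In general,
(NI) is known to give superpolynomial decay for observables with sufficiently
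many derivatives along the flow \cite{Do2,FMT}, and hence the central limit
theorem for their sums $S_nf$ \cite{MT}.

We show that the answer to Problem~\ref{MainProblem} is negative for every
finite $r$.  In each dimension $d>r+1$ there is a $C^r$ flow with a mixing
hyperbolic attractor which satisfies (NI) and $\dim E^u=1$, and none of whose
equilibrium states mixes exponentially (Theorem~\ref{ThmOne}).  In particular
there is a $C^2$ example in dimension four, so the assertion of \cite{Ar}
cannot hold in that generality.  If $d$ is large in terms of $r$ and
$\varepsilon$, one can moreover find a $C^\infty$ observable for which, under
the SRB measure, $\rho_f(t)$ is not $O(t^{-2\varepsilon})$ and
$S_nf/n^{1-\varepsilon}$ is not tight (Theorem~\ref{ThmTwo}).  The closed
orbits of these flows cannot be counted with a power saving
(Theorem~\ref{ThmThree}).

The paper proceeds as follows.  Section~\ref{Sect2} introduces solenoids with
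stable slices of large dimension and recalls the facts needed about their
suspensions.  In Section~\ref{Sect3} we show that a H\"older function of the
angle becomes of class $C^r$ after adding a coboundary.  This reverses the
device by which Sinai \cite{Si} made H\"older functions depend on the future
only, see \cite[Lemma~1.6]{Bo2}.  In Section~\ref{Sect4} the result is applied
to a devil's staircase.  The continuity of the staircase gives (NI), while its
values are nearly always rational with a controlled denominator.  That roofs
with this kind of approximate arithmeticity slow down mixing is the principle
behind \cite{Ru,Po,Do2}; Section~\ref{Sect5} gives a direct quantitative
version.  The main theorems are proved in Sections~\ref{Sect6} and~\ref{Sect7}.

Our examples are proper attractors, and their dimension grows with $r$.  They
say nothing about $C^\infty$ flows or about Anosov flows.

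\section{Thick Solenoids and Their Suspensions}\label{Sect2}\noindent
Let $\T=\R/\Z$, and let $|\cdot|$ be the maximum norm on $\R^D$.  We fix
$D\geq2$ and an even integer $L\geq2$, and put
\begin{equation}\label{eq:Param}
  b=L^D,\qquad \lambda=\frac1{32L},\qquad
  \sigma=\frac{\log b}{\log(1/\lambda)}.
\end{equation}
Note that $\sigma\to D$ as $L\to\infty$.  Constants $c,C>0$ may depend on all
fixed parameters and may change from line to line.

\begin{lemma}\label{Curve}
  There is a smooth map $\gamma\colon\T\to[0,1]^D$ such that
  \begin{equation*}
    |\gamma(x+j/b)-\gamma(x)|\geq\frac1{4L},\qquad x\in\T,\ j=1,\dots,b-1.
  \end{equation*}
\end{lemma}

\begin{proof}
  The grid $\{1,\dots,L\}^{D-1}$ has a Hamiltonian path.  Hence
  $\{1,\dots,L\}^D$ is spanned by a planar $L\times L^{D-1}$ grid, which has a
  Hamiltonian cycle because $L$ is even.  Let $\gamma_0\colon\T\to[1,L]^D$ run
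  through this cycle, traversing one edge linearly on each interval
  $[i/b,(i+1)/b]$.

  The points $\gamma_0(x)$ and $\gamma_0(x+j/b)$ lie at the same fraction
  $\theta$ of two different edges.  Disjoint edges are at distance at least
  $1$.  If the edges meet, they are consecutive, with directions $e$ and
  $e'\neq-e$, and the distance of the two points is
  $|(1-\theta)e+\theta e'|\geq1/2$.  It remains to mollify $\gamma_0/L$ with a
  uniform error of at most $1/(8L)$.
\end{proof}

Let $Q=[-2,2]^D$ and $N=\T\times Q$, let $\pr\colon N\to\T$ be the projection,
and define
\begin{equation*}
  T\colon N\to N,\qquad T(x,y)=\bigl(bx,\ \lambda y+\gamma(x)\bigr).
\end{equation*}
Then $T(N)\subset\T\times[-3/2,3/2]^D$.  Since $4\lambda<1/(4L)$,
Lemma~\ref{Curve} shows that $T$ is an embedding.  The solenoid
$\Sol=\bigcap_{n\geq0}T^n(N)$ is a hyperbolic attractor of $T$ with
one-dimensional unstable direction, and its local stable manifolds are the
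fibres of $\pr$.  A point $p\in\Sol$ is determined by the sequence
$(\pr T^{-n}p)_{n\geq0}$, and every backward orbit of $x\mapsto bx$ occurs in
this way.  We code $\Sol$ by $\Omega=\{0,\dots,b-1\}^\Z$ through the H\"older
surjection $\omega\mapsto p(\omega)$ given by
\begin{equation*}
  \pr T^np(\omega)=\sum_{j\geq0}\omega_{n+j}\,b^{-j-1}\pmod 1,\qquad n\in\Z.
\end{equation*}

Let $M$ be the suspension of $T$ with height $13$, that is, the manifold of
dimension $d=D+2$ obtained from $\operatorname{int}N\times(-1,14)$ by
identifying $(p,13+s)$ with $(Tp,s)$ for $|s|<1$.  Let $\Lambda\subset M$ be
the image of $\Sol\times[0,13]$.  Fix a smooth function
$\varpi\colon\R\to[0,1/2]$ of integral $1$ with support in $(9,12)$.  For
$F\in C^r(N)$ with $|F|\leq1$ we consider the $C^r$ vector field
\begin{equation}\label{eq:VF}
  V_F=\bigl(1+\varpi(s)F(p)\bigr)^{-1}\,\partial_s .
\end{equation}
Time changes preserve hyperbolicity, see \cite{FH}.  Thus $\Lambda$ is a
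hyperbolic attractor of $V_F$ with $\dim E^u=1$.  The return time to
$\{s=0\}$ is
\begin{equation*}
  \tau=13+F\in[12,14],\qquad\hbox{and we write}\quad
  \tau_n=\sum_{i=0}^{n-1}\tau\circ T^i.
\end{equation*}
The flow on $\Lambda$ is therefore the translation flow on
\begin{equation*}
  \Sol^\tau=(\Sol\times\R)\big/\bigl((p,s+\tau(p))\sim(Tp,s)\bigr).
\end{equation*}
For $0\leq s\leq9$ the flow has unit speed, and the coordinates $(p,s)$ of
$\Lambda$ and of $\Sol^\tau$ agree.

\begin{remark}\label{Closed}
  We may replace $M$ by a closed manifold.  Indeed, take a compact sublevel
  set of a smooth Lyapunov function \cite{Wi} for the attractor $\Lambda$ of
  $\partial_s$.  Glue two copies of it along their boundaries by means of flow
  collars, and reverse time on the second copy.  This gives a smooth Axiom~A
  flow on a closed $d$-manifold.  Every vector field below is a positive $C^r$
  multiple of $\partial_s$, and the factor, like the observables, may be cut
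  off outside a neighbourhood of $\Lambda$.
\end{remark}

We need the following classical facts.

\begin{thm}\label{Facts}
  Consider the flow of $V_F$ on $\Lambda$, and let $\eta>0$ be its topological
  entropy.
  \begin{itemize}
  \item[(i)] Every equilibrium state has the form
    $\bar\mu=(\mu\otimes ds)/\int\tau\,d\mu$, where $\mu$ is the image of an
    ergodic shift-invariant measure on $\Omega$, again denoted by $\mu$, with
    the following Gibbs property.  For some H\"older function $G$ on $\Omega$
    and all $\omega$ and $n$,
    \begin{equation}\label{eq:Gibbs}
      C^{-1}\leq\mu[\omega_0,\dots,\omega_{n-1}]\,
      \exp\Bigl(-\sum_{j=0}^{n-1}G\bigl((\omega_{i+j})_{i\in\Z}\bigr)\Bigr)\leq C.
    \end{equation}
    For the SRB measure the digits $\omega_i$ are independent and uniform.
    For the measure of maximal entropy, $G(\omega)=-\eta\,\tau(p(\omega))$.
  \item[(ii)] If the flow has no non-constant continuous eigenfunction, then
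    it is topologically mixing and every equilibrium state is mixing.
  \end{itemize}
\end{thm}

\begin{proof}
  For (i) see \cite{Bo2,BR,PP}; for (ii) see \cite{Bo1,BR,Ra}.
\end{proof}

\section{A Basic Smoothing Argument}\label{Sect3}\noindent
Consider a function of the angle which oscillates at scale $b^{-n}$.  After
composition with $T^{-l}$ it oscillates at scale $b^{l-n}$ in the unstable
direction and at scale $\lambda^l$ in the stable one.  For a suitable $l$ both
scales are much larger than $b^{-n}$, whereas the cohomology class has not
changed.  We first extend such compositions from $\Sol$ to $N$.

\begin{lemma}\label{Extension}
  For $g\in C^\infty(\T)$ and $l\geq0$ there is $\Ext_lg\in C^\infty(N)$ which
  equals $g\circ\pr\circ\,T^{-l}$ on $\Sol$ and satisfies
  $\|\Ext_lg\|_\infty\leq\|g\|_\infty$ and
  \begin{equation}\label{eq:ExtBound}
    \|\Ext_lg\|_{C^k}\leq C_k\sum_{j=0}^k\|g^{(j)}\|_\infty\,
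    b^{-jl}\,\lambda^{-(k-j)l},\qquad k=0,1,2,\dots,
  \end{equation}
  where $C_k$ does not depend on $g$ or $l$.
\end{lemma}

\begin{proof}
  We have $T^l(z,y)=\bigl(b^lz,\,c_l(z)+\lambda^ly\bigr)$ with
  $c_l(z)=\sum_{i=1}^l\lambda^{i-1}\gamma(b^{l-i}z)$.  Choose a smooth
  $\zeta\colon\R^D\to[0,1]$ which equals $1$ on $[-3/2,3/2]^D$ and is
  supported in the interior of $Q$, and set
  \begin{equation*}
    \Ext_lg(x,y)=\sum_{z\in\T:\ b^lz=x}g(z)\,
    \zeta\bigl(\lambda^{-l}(y-c_l(z))\bigr).
  \end{equation*}
  This function is smooth.  As $T^l$ is injective on $N$, the cubes
  $c_l(z)+\lambda^lQ$ with $b^lz=x$ are disjoint, so at most one term
  contributes near a given point.  If $p\in\Sol$ and $T^{-l}p=(z,y)$, then
  $|y|\leq3/2$, and hence $\Ext_lg(p)=g(z)$.

  Along an inverse branch $z(x)=(x+\mathrm{const})/b^l$, the $j$th derivative
  of $g(z(x))$ is bounded by $\|g^{(j)}\|_\infty b^{-jl}$.  Each derivative of
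  \begin{equation*}
    c_l(z(x))=\sum_{i=1}^l\lambda^{i-1}\gamma\bigl(b^{-i}(x+\mathrm{const})\bigr)
  \end{equation*}
  is bounded uniformly in $l$.  The derivatives of order $j$ of the factor
  containing $\zeta$ are therefore bounded by $C_j\lambda^{-jl}$, and
  \eqref{eq:ExtBound} follows from the Leibniz rule.
\end{proof}

\begin{thm}\label{Smoothing}
  Let $h\colon\T\to[0,1/2]$ be H\"older of exponent $\delta\in(0,1)$, and
  assume that
  \begin{equation}\label{eq:Threshold}
    r<\delta\,(1+\sigma).
  \end{equation}
  For every sufficiently large integer $n_0$ there are $F\in C^r(N)$ and a
  H\"older function $u$ on $N$, with $|F|\leq1$ and $|u|\leq1$, such that
  \begin{equation}\label{eq:Cohom}
    F=h\circ\pr+\,u-u\circ T\qquad\hbox{on }\Sol.
  \end{equation}
  If $h$ is locally constant outside a compact set $K$, then $u$ vanishes at
  every $p\in\Sol$ which satisfies
  \begin{equation}\label{eq:uZero}
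    \dist(\pr T^{-j}p,K)>b^{1-n}\qquad\hbox{for all $n>n_0$ and $1\leq j\leq n$.}
  \end{equation}
\end{thm}

\begin{proof}
  Fix a smooth probability density supported in $[-1,1]$.  Let $H_n$ be the
  mollification of $h$ by this density at scale $b^{-n}$, and let
  $h_n=H_n-H_{n-1}$.  Then
  \begin{equation*}
    h=H_{n_0}+\sum_{n>n_0}h_n,\qquad
    \|h_n^{(j)}\|_\infty\leq C_j\,b^{(j-\delta)n},\quad j\geq0.
  \end{equation*}
  Put $l_n=\lfloor n\sigma/(1+\sigma)\rfloor$.  Since
  $\lambda^{-1}=b^{1/\sigma}$, both $b^{n-l_n}$ and $\lambda^{-l_n}$ are at
  most $b^{1+n/(1+\sigma)}$.  By \eqref{eq:ExtBound},
  \begin{equation}\label{eq:Balanced}
    \|\Ext_{l_n}h_n\|_{C^k}\leq C_k\,b^{\,n\,(k/(1+\sigma)-\delta)}
  \end{equation}
  for all integers $k\geq0$.  By interpolation the same bound holds with $r$
  in place of~$k$.  Define
  \begin{equation*}
    F=H_{n_0}\circ\pr+\sum_{n>n_0}\Ext_{l_n}h_n,\qquad
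    u=\sum_{n>n_0}\ \sum_{j=1}^{l_n}\Ext_jh_n .
  \end{equation*}
  The first series converges in $C^r(N)$, by \eqref{eq:Threshold} and
  \eqref{eq:Balanced}.  The $n$th term of the second series has supremum at
  most $Cnb^{-\delta n}$ and $C^1$ norm at most $Cn(b+\lambda^{-1})^n$.  By
  interpolation this series converges in some H\"older norm.  Both $|F|\leq1$
  and $|u|\leq1$ hold once $n_0$ is large.

  On $\Sol$ the inner sums telescope, and we obtain
  \begin{equation*}
    u\circ T-u=\sum_{n>n_0}\bigl(h_n\circ\pr-\,h_n\circ\pr\circ\,T^{-l_n}\bigr)
    =h\circ\pr-\,F,
  \end{equation*}
  which is \eqref{eq:Cohom}.  Finally, if $h$ is locally constant outside $K$,
  then $h_n(x)=0$ whenever $\dist(x,K)>b^{1-n}$.  As $l_n\leq n$, this gives
  the last assertion.
\end{proof}

\section{Staircase Roofs and Non-Integrability}\label{Sect4}\noindent
Let $m$ be an integer with $2\leq m<b$, and put
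\begin{equation*}
  \delta=\frac{\log m}{\log b}.
\end{equation*}
Let $\nu$ be the law of $\sum_{j\geq0}\omega_jb^{-j-1}$ for independent digits
$\omega_j$ which are uniform on $\{0,\dots,m-1\}$, and let $K$ be the support
of $\nu$.  For each $k$ the set $K$ is covered by $m^k$ intervals of length
$b^{-k}$ with disjoint interiors, each of mass $m^{-k}=b^{-\delta k}$.  Define
\begin{equation*}
  h(x)=\dist\bigl(\nu[0,x],\Z\bigr),\qquad 0\leq x\leq1.
\end{equation*}
Since $h(0)=h(1)=0$, this is a function $\T\to[0,1/2]$.  It is H\"older of
exponent~$\delta$, locally constant outside $K$, and not identically zero.

If $x=\sum_j\omega_jb^{-j-1}$ and $\omega_j\geq m$ for some $j<k$, then $x$ is
interior to none of the $m^k$ intervals, so that $m^kh(x)\in\Z$.  Consequently
every code of a point of
\begin{equation*}
  B_k=\{p\in\Sol\colon\ m^kh(\pr p)\notin\Z\}
\end{equation*}
belongs to $\Omega_k=\{\omega\in\Omega\colon\ \omega_0,\dots,\omega_{k-1}<m\}$.

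\begin{lemma}\label{Rare}
  For each measure $\mu$ as in Theorem~\ref{Facts}\,{\rm(i)} there is $a>0$
  such that
  \begin{equation}\label{eq:Rare}
    \mu(B_k)\leq\mu(\Omega_k)\leq m^{-ak},\qquad k\geq1.
  \end{equation}
  In the case of the SRB measure one may take $a=1/\delta-1$.
\end{lemma}

\begin{proof}
  By \eqref{eq:Gibbs}, the conditional probability of $\omega_k=b-1$ given
  $\omega_0,\dots,\omega_{k-1}$ is bounded below by some $c\in(0,1)$,
  uniformly in $k\geq0$.  Hence $\mu(\Omega_k)\leq(1-c)^k$.  For independent
  uniform digits, $\mu(\Omega_k)=(m/b)^k=m^{-(1/\delta-1)k}$.
\end{proof}

From now on we assume \eqref{eq:Threshold} and take $F$ and $u$ from
Theorem~\ref{Smoothing}.  Let $\mu_0$ be the measure on $\Sol$ which
corresponds to the SRB measure.  It is $T$-invariant and projects to Lebesgue
measure on $\T$, and the $b^{-n}$-neighbourhood of $K$ has length at most
$3(m/b)^n$.  By \eqref{eq:uZero} we may therefore fix $n_0$ so large that
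\begin{equation}\label{eq:uMostlyZero}
  \mu_0\{u\neq0\}\leq\sum_{n>n_0}3n\,(m/b)^{n-1}\leq\frac14 .
\end{equation}
Let $\varphi_t$ be the flow of $V_F$.  By \eqref{eq:Cohom} its return time
satisfies
\begin{equation}\label{eq:Roof}
  \tau=R+u-u\circ T\quad\hbox{on }\Sol,\qquad\hbox{where }R=13+h\circ\pr .
\end{equation}

\begin{prop}\label{NonInt}
  The attractor $\Lambda$ of $V_F$ satisfies {\rm(NI)}.  It is topologically
  mixing, and all its equilibrium states are mixing.
\end{prop}

\begin{proof}
  By \eqref{eq:Roof}, the map $(p,s)\mapsto(p,s-u(p))$ conjugates the flows on
  $\Sol^\tau$ and $\Sol^R$.  Local strong leaves are defined by the asymptotic
  behaviour of orbits, so we may work in $\Sol^R$.  Let
  \begin{equation*}
    \psi(t)=\sum_{j\geq1}h(t/b^j),\qquad t\in\R.
  \end{equation*}
  As $h$ is H\"older and $h(0)=0$, the function $\psi$ is continuous and
  $0\leq\psi(t)\leq C\log(2+|t|)$.  We claim that
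  \begin{equation}\label{eq:NotPeriodic}
    \hbox{for no $P>0$ is the function $t\mapsto\psi(t+P)-\psi(t)$ constant.}
  \end{equation}
  Indeed, the logarithmic bound would force the constant to be zero, and
  $\psi$ would be bounded.  But
  $\psi(b^nt)=\psi(t)+\sum_{j=0}^{n-1}h(b^jt)$, so that
  $\int_0^1\psi(b^nt)\,dt\geq n\int_\T h\to\infty$.

  For $t\in\R$ let $\iota(t)\in\Sol$ be the point with
  $\pr T^{-n}\iota(t)=t/b^n\bmod1$ for all $n\geq0$.  The curves
  \begin{equation*}
    \Gamma_\kappa(t)=\bigl(\iota(t),\,\kappa-\psi(t)\bigr)\in\Sol^R,
    \qquad\kappa\in\R,
  \end{equation*}
  satisfy $\varphi_{-13n}\Gamma_\kappa(t)=\Gamma_\kappa(t/b^n)$.  Hence they
  are strong unstable leaves.  Since $R$ factors through $\pr$, two points
  $(p,s)$ and $(p',s)$ with $\pr p=\pr p'$ lie on one strong stable leaf.  This
  applies to $p=\iota(t)$ and $p'=\iota(t+b^l)$, which are at distance at most
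  $4\lambda^l$.

  Suppose that the foliations are jointly integrable, and take $l$ large.  Let
  $t_0\in\R$, $z=(\iota(t_0),0)$ and $z'=(\iota(t_0+b^l),0)$.  For $t$ near
  $t_0$, the point $(\iota(t),\psi(t_0)-\psi(t))$ belongs to
  $W^{uu}_\varepsilon(z)$.  Its local strong stable leaf meets the local weak
  unstable leaf of $z'$ at $(\iota(t+b^l),\psi(t_0)-\psi(t))$.  This point
  lies on the local strong unstable leaf of $z'$ only if
  \begin{equation*}
    \psi(t_0)-\psi(t)=\psi(t_0+b^l)-\psi(t+b^l).
  \end{equation*}
  Thus $\psi(\,\cdot+b^l)-\psi$ is locally constant, contrary to
  \eqref{eq:NotPeriodic}.  This proves (NI).

  Now let $\Psi$ be continuous and non-constant, with
  $\Psi\circ\varphi_t=e(\xi t)\,\Psi$; here and below
  $e(y)=\exp(2\pi\sqrt{-1}\,y)$.  By transitivity, $\xi\neq0$ and $|\Psi|$ is
  a positive constant.  Moreover $\Psi$ is constant on strong leaves.  It
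  follows that
  \begin{equation*}
    \Psi(\iota(t),0)=e\bigl(\xi\psi(t)\bigr)\,\Psi(\Gamma_0(0))
    \quad\hbox{and}\quad\Psi(\iota(t+1),0)=\Psi(\iota(t),0).
  \end{equation*}
  The continuous function $\xi\,(\psi(t+1)-\psi(t))$ is then integer-valued,
  which again contradicts \eqref{eq:NotPeriodic}.  We conclude by
  Theorem~\ref{Facts}\,(ii).
\end{proof}

\section{Ergodic Sums of the Time-One Map}\label{Sect5}\noindent
An orbit avoids $B_k$ for about $m^{ak}$ returns.  During that time its return
times, corrected by $u$, stay in a fixed coset of $m^{-k}\Z$.  We exploit this
with an observable that oscillates at all the frequencies $m^k$ along the
flow.

Choose $\chi\in C^\infty(\R)$ with support in $(2,4)$ and
$\sum_{j\in\Z}\chi(s+j)=1$.  For $\beta>0$ let
\begin{equation}\label{eq:g}
  \Phi(s)=\sum_{k\geq1}m^{-\beta k}\cos(2\pi m^ks),\qquad g=\chi\,\Phi.
\end{equation}
Then $g\in C^{\beta'}$ for all $\beta'<\beta$.  Furthermore
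$\sum_{j\in\Z}g(s+j)=\Phi(s)$, and so $\int g=0$.  Given a H\"older function
$v$ on $N$ with $|v|\leq1$, define $f$ on $M$ by
\begin{equation}\label{eq:f}
  f(p,s)=g\bigl(s+v(p)\bigr)\quad\hbox{for }1\leq s\leq5,\qquad
  f=0\quad\hbox{elsewhere.}
\end{equation}
This function is H\"older, and it has mean zero for every equilibrium state.

\begin{prop}\label{Sums}
  Let $\bar\mu$ be an equilibrium state, let $a$ be as in \eqref{eq:Rare}, and
  let $0<\beta<a$.  Assume that $\mu\{u+v=0\}\geq3/4$.  Then there is $c>0$
  such that
  \begin{equation}\label{eq:Sums}
    \bar\mu\bigl\{|S_nf|\geq c\,n^{1-\beta/a}\bigr\}\geq c
    \qquad\hbox{for infinitely many }n.
  \end{equation}
\end{prop}

\begin{proof}
  We only use starting points $(p,t)$ with $p\in\Sol$ and $0\leq t\leq1$.  On
  this set, $\bar\mu\geq\frac1{14}\,\mu\otimes dt$.  For $j\geq0$,
  \begin{equation*}
    f\bigl(\varphi_j(p,t)\bigr)
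    =\sum_{i\geq0}g\bigl(j+t-\tau_i(p)+v(T^ip)\bigr),
  \end{equation*}
  and the $i$th term vanishes unless $\tau_i(p)<j<\tau_i(p)+5$.

  Let $n>5$, and let $I=I(p,n)$ be the number of $i\geq0$ with
  $\tau_i(p)\leq n-5$.  Then $(n-5)/14\leq I\leq n$.  For $i<I$, summing the
  $i$th term over $0\leq j<n$ is the same as summing it over $j\in\Z$.  At
  most one index $i\geq I$ contributes to $S_nf$, and it does so for at most
  two values of $j$.  Therefore
  \begin{equation}\label{eq:Lacunary}
    \bigl|S_nf(p,t)-P(t)\bigr|\leq2\|g\|_\infty,
  \end{equation}
  where
  \begin{align*}
    P(t)&=\sum_{i<I}\Phi\bigl(t-\tau_i(p)+v(T^ip)\bigr)
    =\operatorname{Re}\sum_{k\geq1}m^{-\beta k}A_k\,e(m^kt),\\
    A_k&=\sum_{i<I}e\Bigl(m^k\bigl(v(T^ip)-\tau_i(p)\bigr)\Bigr).
  \end{align*}

  Now let $k$ be large and take $n=\lfloor m^{ak}/4\rfloor$.  By
  \eqref{eq:Rare} and the invariance of $\mu$, with probability at least $3/4$
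  none of the points $p,Tp,\dots,T^{n-1}p$ lies in $B_k$.  By \eqref{eq:Roof},
  \begin{equation*}
    v(T^ip)-\tau_i(p)=(u+v)(T^ip)-u(p)-\sum_{l<i}R(T^lp),
  \end{equation*}
  and on this event the last sum belongs to $m^{-k}\Z$ for all $i<I$.  Thus
  \begin{equation*}
    |A_k|=\Bigl|\,\sum_{i<I}e\bigl(m^k(u+v)(T^ip)\bigr)\Bigr|.
  \end{equation*}
  By the ergodic theorem, with probability tending to $1$ as $k\to\infty$, at
  least two thirds of the $I$ terms on the right are equal to $1$.  Hence, for
  large $k$, there is a set of points $p$ of $\mu$-measure at least $1/2$ on
  which $|A_k|\geq I/3\geq n/50$.  On that set,
  \begin{equation}\label{eq:L2}
    \|P\|_{L^2[0,1]}\geq2^{-1/2}\,m^{-\beta k}|A_k|\geq c\,n^{1-\beta/a}.
  \end{equation}

  The series $P$ is lacunary, with ratio $m\geq2$.  So
  $\|P\|_{L^4}\leq C\|P\|_{L^2}$ with a constant that does not depend on the
  coefficients \cite[Ch.~V, Theorem~8.20]{Zy}.  By the Paley--Zygmund
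  inequality, $|P(t)|\geq\frac12\|P\|_{L^2}$ on a set of $t\in[0,1]$ of
  measure at least $\frac9{16}C^{-4}$.  Since $\beta<a$, the error in
  \eqref{eq:Lacunary} is negligible against \eqref{eq:L2}, and \eqref{eq:Sums}
  follows from Fubini's theorem.
\end{proof}

\section{Failure of Exponential Mixing}\label{Sect6}\noindent
It remains to choose the parameters.  Let $0<\varepsilon<1/2$.  If
$\rho_f(n)=O(n^{-2\varepsilon})$, then
$\int(S_nf)^2\,d\bar\mu=O(n^{2-2\varepsilon})$, and the laws of
$S_nf/n^{1-\varepsilon}$ are tight.  So for $\beta<\varepsilon a$ the estimate
\eqref{eq:Sums} implies that
\begin{equation}\label{eq:Slow}
  S_nf/n^{1-\varepsilon}\ \hbox{ is not tight}\qquad\hbox{and}\qquad
  \limsup_{n\to\infty}\,n^{2\varepsilon}|\rho_f(n)|=\infty.
\end{equation}
In particular, $n^{-1/2}S_nf$ does not converge in law.

\begin{thm}\label{ThmOne}
  Let $r\geq2$, and let $d>r+1$ be an integer.  There is a $C^r$ vector field
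  on a closed $d$-dimensional manifold with a hyperbolic attractor $\Lambda$
  such that:
  \begin{itemize}
  \item[(i)] $\dim E^u=1$, and the strong stable and unstable foliations are
    not jointly integrable;
  \item[(ii)] $\Lambda$ is topologically mixing, and every equilibrium state
    is mixing;
  \item[(iii)] for every equilibrium state and every $\varepsilon\in(0,1/2)$
    there is a H\"older function $f$ of mean zero which satisfies
    \eqref{eq:Slow}.
  \end{itemize}
  In particular, no equilibrium state is exponentially mixing.
\end{thm}

\begin{proof}
  Take $D=d-2$ and $m=b-1$.  As $L\to\infty$ we have
  $\delta(1+\sigma)\to d-1>r$, so \eqref{eq:Threshold} holds for large even
  $L$.  Consider the vector field $V_F$ of Section~\ref{Sect4}, transferred to
  a closed manifold by Remark~\ref{Closed}.  Proposition~\ref{NonInt} gives
  (i) and (ii).  For (iii), apply Proposition~\ref{Sums} with $v=-u$ and
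  $0<\beta<\varepsilon a$.
\end{proof}

The observable in this proof inherits the low regularity of $u$.  For the SRB
measure the correction by $u$ can be dropped, thanks to
\eqref{eq:uMostlyZero}.  A thinner Cantor set then allows for large $\beta$.

\begin{thm}\label{ThmTwo}
  Let $r\geq2$ and $0<\varepsilon<1/2$, and let $d$ be an integer with
  \begin{equation}\label{eq:Dim}
    d>1+r+\frac{r(r+1)}{\varepsilon}.
  \end{equation}
  There is a $C^r$ vector field on a closed $d$-dimensional manifold, with an
  attractor as in Theorem~\ref{ThmOne}, and a $C^\infty$ function which has
  mean zero and satisfies \eqref{eq:Slow} with respect to the SRB measure.
\end{thm}

\begin{proof}
  Take $D=d-2$.  By \eqref{eq:Dim} we can choose $\delta_0$ with
  \begin{equation*}
    \frac r{d-1}<\delta_0<\Bigl(1+\frac{r+1}{\varepsilon}\Bigr)^{-1}.
  \end{equation*}
  Let $m=\lfloor b^{\delta_0}\rfloor$.  For large even $L$, condition
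  \eqref{eq:Threshold} holds and $a=1/\delta-1$ satisfies
  $\varepsilon a>r+1$.  The assertions of Theorem~\ref{ThmOne} hold for $V_F$
  by the same proof.  Fix $\beta$ with $r+1<\beta<\varepsilon a$.  The
  function $g$ in \eqref{eq:g} is then of class $C^{r+1}$.  By
  \eqref{eq:uMostlyZero}, Proposition~\ref{Sums} applies to the SRB measure
  with $v=0$.  Thus $f(p,s)=g(s)$ satisfies \eqref{eq:Sums}.

  We now move the roughness of $g$ from the observable into the vector field.
  Let $\kappa>0$ be so small that $\theta(s)=s+\kappa g(s)$ has positive
  derivative.  Define $\Theta(p,s)=(p,\theta(s))$ for $2\leq s\leq4$, and let
  $\Theta$ be the identity elsewhere.  This is a $C^{r+1}$ diffeomorphism of
  $M$.  The vector field $V'=\Theta_*V_F$ equals
  $\theta'(\theta^{-1}(s))\,\partial_s$ for $2\leq s\leq4$ and $V_F$ elsewhere.
  Hence it is a positive $C^r$ multiple of $\partial_s$.  Being conjugate to
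  $V_F$, it has all the properties listed in Theorem~\ref{ThmOne}, and its SRB
  measure is the image of that of $V_F$.

  Choose $q\in C^\infty(\R)$ with support in $(1,5)$ and $q(s)=s$ on $[2,4]$.
  Let
  \begin{equation*}
    f_0(p,s)=q(s)-q(s-4)\quad\hbox{for }1\leq s\leq9,\qquad
    f_0=0\quad\hbox{elsewhere.}
  \end{equation*}
  Then $f_0\in C^\infty(M)$ and $f_0\circ\Theta=f_0+\kappa f$.  The flow
  $\varphi_t$ of $V_F$ has unit speed for $0\leq s\leq9$.  On $\Lambda$ we
  therefore have $f_0=q-q\circ\varphi_{-4}$, where $q$ is regarded as a
  function supported in $\{1<s<5\}$.  Consequently $f_0\circ\Theta$ has mean
  zero, and
  \begin{equation*}
    \bigl|S_n(f_0\circ\Theta)-\kappa\,S_nf\bigr|\leq8\|q\|_\infty .
  \end{equation*}
  The sums of $f_0$ along the flow of $V'$ have the same law as the sums
  $S_n(f_0\circ\Theta)$ along the flow of $V_F$.  So they satisfy
  \eqref{eq:Sums}, and \eqref{eq:Slow} follows.  Remark~\ref{Closed} provides
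  the closed manifold.
\end{proof}

\begin{example}
  Take $D=2$, $L=64$ and $m=4095$.  Then $b=2^{12}$, $\lambda=2^{-11}$,
  $\sigma=12/11$ and $\delta(1+\sigma)>2.09$.  Thus a suspension of a solenoid
  in the solid torus, with a $C^2$ roof function, already gives a negative
  answer to Problem~\ref{MainProblem}.
\end{example}

\begin{example}
  For $\varepsilon$ close to $1/2$, condition \eqref{eq:Dim} is satisfied as
  soon as $d>(r+1)(2r+1)$.  In these dimensions the central limit theorem for
  the time-one map fails for a $C^\infty$ observable.  For $C^2$ vector fields
  this means $d\geq16$.
\end{example}

\section{The Counting of Closed Orbits}\label{Sect7}\noindent
Let $\mathcal N(\ell)$ be the number of closed orbits in $\Lambda$ of least
period at most $\ell$.  Since the flow is mixing,
$\mathcal N(\ell)\sim\li(e^{\eta\ell})$, see \cite{PP}.  For geodesic flows of
negatively curved surfaces \cite{PS}, and for mixing $C^\infty$ Anosov flows in
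dimension three \cite{TZ}, the error is exponentially smaller than the main
term.  In our examples too many orbits have the same length for this to be
true.

\begin{thm}\label{ThmThree}
  For the flows constructed in Theorems~\ref{ThmOne} and~\ref{ThmTwo} there is
  no $\eta'<\eta$ such that
  $\mathcal N(\ell)=\li(e^{\eta\ell})+O(e^{\eta'\ell})$.
\end{thm}

\begin{proof}
  It suffices to treat $V_F$.  Suppose that the estimate holds with some
  $\eta'\in(0,\eta)$.  Fix an integer $A\geq15$ with $A(\eta-\eta')>\log m$,
  let $k$ be large, and put $\ell=Ak$.  The number of closed orbits with
  length in $(\ell-1,\ell]$ is then at least $c\,e^{\eta\ell}/\ell$.  We split
  these orbits into two classes.

  The main term is continuous, so the jumps of $\mathcal N$ in
  $(\ell-1,\ell]$ are $O(e^{\eta'\ell})$.  Hence at most $Cm^ke^{\eta'\ell}$
  of the orbits have their length in $m^{-k}\Z$.

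  Any other orbit corresponds to a periodic orbit of $T$, of least period $n$
  with $k\leq n\leq\ell$.  By \eqref{eq:Roof} its length is
  $\tau_n(p)=\sum_{i<n}R(T^ip)$, so we may choose the point $p$ of this orbit
  in $B_k$.  Now $p$ has an $n$-periodic code $\omega$, and
  $\omega\in\Omega_k$.  Let $\mu$ correspond to the measure of maximal
  entropy.  By \eqref{eq:Gibbs}, the cylinder
  $[\omega_0,\dots,\omega_{n-1}]\subset\Omega_k$ has measure at least
  $c\,e^{-\eta\ell}$.  For fixed $n$, different orbits give disjoint
  cylinders.  By Lemma~\ref{Rare}, the second class therefore contains at most
  $C\ell\,e^{\eta\ell}m^{-ak}$ orbits.  Altogether,
  \begin{equation*}
    \frac c{Ak}\leq C\,m^ke^{-(\eta-\eta')Ak}+C\,Ak\,m^{-ak}.
  \end{equation*}
  The right-hand side decays exponentially in $k$, which is a contradiction.
\end{proof}

\section{Concluding Remarks}\label{Sect8}\noindent
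1. There is no conflict with the rapid mixing theorems of \cite{Do2,FMT} or
with the central limit theorem of \cite{MT}.  These ask for a number of
derivatives along the flow which depends on the flow.  For a $C^r$ vector
field even a $C^\infty$ observable may have only about $r+1$ such derivatives.
Theorem~\ref{ThmTwo} shows that the number required is not bounded over the
attractors satisfying (NI).  Nor is there a conflict with \cite{ABV,AM,DV}.
Our examples have $\lambda b>1$, so that the bunching condition for a $C^1$
strong stable foliation fails.

2. The smoothness obtained is limited by \eqref{eq:Threshold}, in which
$\sigma$ is the Hausdorff dimension of the stable slices of $\Sol$.  As
$1+\sigma<d-1$, the method cannot produce a $C^\infty$ example.  We have not
determined whether the range $r<d-1$ in Theorem~\ref{ThmOne} is optimal.  What
the theorem does show is that a positive answer to Problem~\ref{MainProblem} in
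dimension $d\geq4$ must assume $r\geq d-1$.

\end{document}
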